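\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\m}{{\mathfrak m}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calc}{{\mathcal C}}
\newcommand{\cali}{{\mathcal I}}
\newcommand{\caln}{{\mathcal N}}
\newcommand{\calo}{{\mathcal O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\pd}{pd}

\newtheorem*{introthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{expl}[prop]{Example}
\newtheorem{defi}[prop]{Definition}

\title[Free normal modules]{Free normal modules, Frobenius neighborhoods
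and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

This note deals with a question that occurs in algebraic form in
\cite{V2} and in geometric form in \cite{Fa} and \cite{BP}: Can one
recognize a complete intersection by its normal bundle?

For the algebraic form let $A$ be a Noetherian local ring, $I$ an ideal
of finite projective dimension and $R=A/I$. Ferrand and Vasconcelos
proved that $I$ is generated by a regular sequence if the conormal
module $I/I^2$ is free over $R$ \cite{Fe}, \cite{V1}. Briggs has shown
that finite projective dimension of $I/I^2$ is enough \cite{Br}.
Vasconcelos conjectured the same for the \emph{normal module}
\[
  N_I\ =\ \Hom_R(I/I^2,R)
\]
\cite[p.~373]{V2}. The difficulty is that dualizing loses information.
For a normal isolated singularity, for instance, $N_I$ is just the
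module of sections of the normal bundle of the smooth locus. A
trivialization of this bundle provides equations to first order and away
from the singular point, and there is no evident reason why these should
come from elements of $I$. The partial results in \cite{DHM} and
\cite{HM} require further homological hypotheses. To our knowledge the
question has been open even for isolated singularities with $N_I$ free.

The geometric form is the special case of cones. Faltings showed that a
smooth subvariety of $\PP^n$ with normal bundle $\bigoplus\calo(a_i)$ is
a complete intersection, provided its codimension is at most $n/2$
\cite{Fa}. In characteristic zero, Basili and Peskine allow arbitrary
line bundles as summands for smooth surfaces in $\PP^4$ \cite{BP}, and
B\u adescu has results of this kind for manifolds of higher dimension,
again in codimension at most $n/2$ \cite{Ba}. Other ambient varieties
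are considered in \cite{Ha}.

Our results are local. They need no grading, no bound on the codimension
and no assumption on the depth of $R$ or of $I/I^2$, and they hold in
every characteristic.

\begin{introthm}
Let $A$ be a Cohen--Macaulay local ring containing a field.
\begin{enumerate}
\item Let $I\subset A$ be a proper ideal of finite projective dimension
with free normal module. If $I$ is a complete intersection at all points
of codimension at most two of $\Spec A/I$, then $I$ is generated by a
regular sequence.
\item Let $A=k[\![x_1,\ldots,x_d]\!]$ with $k$ separably closed, and let
$X$ be a connected local complete intersection of codimension $c\le d-3$
in the punctured spectrum of $A$. If the normal bundle of $X$ is trivial,
or an iterated extension of trivial bundles, then the ideal of $X$ is
generated by $c$ elements.
\end{enumerate}
\end{introthm}

These are Theorems~\ref{thm_module} and~\ref{thm_bundle}. Thus an
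irreducible isolated singularity of dimension at least three is a
complete intersection if and only if its normal bundle is trivial. This
fails in dimension two (Example~\ref{sharp}). Applied to cones, (2)
removes the bound on the codimension from Faltings' criterion, for all
connected local complete intersections of dimension at least two,
reduced or not (Corollary~\ref{cor_proj}).

The proof rests on one count, which is carried out in Section~2 after
some preparations in Section~1. In characteristic $p$ consider the
thickening $X_q$ of $X$ defined by the $q$-th powers of its equations,
$q=p^e$. Its associated graded scheme is a truncation of the normal
cone, and so under our hypothesis $\calo_{X_q}$ is built from $q^c$
copies of $\calo_X$. The intermediate cohomology of $X_q$ therefore has
length $O(q^c)$. But $\calo_{X_q}$ is also a Frobenius pull-back from the
ambient space, and this forces growth of order $q^d$ unless the
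cohomology vanishes. Once it vanishes, nothing obstructs the lifting of
the first order equations. Section~3 transfers the outcome to
characteristic zero, and Section~4 draws the conclusions. The use of
Frobenius on modules of finite projective dimension and the reduction to
positive characteristic are techniques of Peskine and Szpiro \cite{PS},
the second in a form due to Hochster. Frobenius thickenings also figure
in the recent paper \cite{BI} on complete intersections of small degree.

We do not prove Vasconcelos' conjecture in full. For free normal modules
Theorem~\ref{thm_module} reduces it to Cohen--Macaulay rings of dimension
two, and this case is not decided here. Nor do we treat normal modules of
positive projective dimension. The restriction on the codimension is the
same as in Flenner's theorem on the Zariski--Lipman conjecture \cite{Fl},
which is the analogous question for the tangent sheaf.

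Throughout, $(A,\m)$ is a Cohen--Macaulay local ring of dimension $d$ and
$U=\Spec A\setminus\{\m\}$. The length of an $A$-module is denoted by
$\ell$. Our reference for standard commutative algebra is \cite{BH}.


\section{Normal bundles and normal modules}

\subsection{Punctured spectra}
For a finite $A$-module $M$ we write $\widetilde M$ for the associated
sheaf on $U$. There are an exact sequence and isomorphisms
\begin{equation}\label{loccoh}
\begin{gathered}
  0\longrightarrow H^0_\m(M)\longrightarrow M\longrightarrow
  \Gamma(U,\widetilde M)\longrightarrow H^1_\m(M)\longrightarrow0,\\
  H^i(U,\widetilde M)\simeq H^{i+1}_\m(M)\quad(i\ge1).
\end{gathered}
\end{equation}
In particular, $M=\Gamma(U,\widetilde M)$ if and only if $\depth M\ge2$.

\begin{defi}
A non-empty closed subscheme $X\subset U$ with ideal sheaf $\cali$ is a
\emph{local complete intersection of codimension} $c\ge1$ if $\cali$ is
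generated by a regular sequence of length $c$ at each point of $X$. Its
\emph{conormal bundle} is $\calc=\cali/\cali^2$ and its \emph{normal
bundle} is the dual of $\calc$. The \emph{ideal of $X$} is the kernel of
$A\to\Gamma(X,\calo_X)$.

A vector bundle on $X$ is \emph{unipotent} if it has a filtration by
subbundles with all quotients isomorphic to $\calo_X$.
\end{defi}

The normal bundle is unipotent if and only if $\calc$ is. If
$H^1(X,\calo_X)=0$ then unipotent bundles are trivial. Note also that a
finite module $M$ with $\widetilde M\simeq\calo_X$ has dimension $d-c$.

\begin{lemma}\label{finite}
Let $X\subset U$ be a local complete intersection of codimension
$c\le d-2$. Then $\Gamma(X,\calo_X)$ is a finite $A$-module, and
$H^i(X,\calo_X)$ has finite length for $1\le i\le d-c-2$.
\end{lemma}

\begin{proof}
By flat base change we may assume $A$ complete, hence a quotient of a
regular ring. Let $R$ be the quotient of $A$ by the ideal of $X$. For
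$\pp\in X$ we have
\[
  \depth R_\pp+\dim A/\pp\ =\ \dim A_\pp-c+\dim A/\pp\ =\ d-c .
\]
Grothendieck's finiteness theorem \cite[Exp.~VIII, Cor.~2.3]{SGA2} says
that $H^j_\m(R)$ is finitely generated, and hence of finite length, for
all $j$ smaller than the minimum of these sums. Now use (\ref{loccoh}).
\end{proof}

\subsection{Free summands}
To show that an ideal is a complete intersection it is enough to find a
large free quotient of its conormal module. This is due to Vasconcelos
\cite{V1}. We include his argument, in the form needed below.

\begin{lemma}\label{summand}
Let $I\subset A$ be a proper ideal of finite projective dimension and
grade $c$. If there is a surjection $\varphi:I\to(A/I)^c$, then $I$ is
generated by a regular sequence of length $c$.
\end{lemma}

\begin{proof}
A non-zero ideal with a finite free resolution contains a non-zerodivisor
\cite[Cor.~1.4.7]{BH}. This settles the case $c=0$. For $c>0$ prime
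avoidance gives a non-zerodivisor $x\in I$ with
$\varphi(x)\notin\m(A/I)^c$. We may assume that $\varphi(x)$ is the first
basis vector. Let $J$ be the kernel of the first component of $\varphi$.
Then $(x)+J=I$ and $(x)\cap J=xI$. Hence $I/(x)\simeq J/xI$ is a direct
summand of $I/xI$, which has finite projective dimension over $A/(x)$.
The ideal $I/(x)$ of $A/(x)$ has grade $c-1$, and the remaining
components of $\varphi$ map it onto $(A/I)^{c-1}$. The lemma follows by
induction.
\end{proof}

In small depth such a quotient is supplied by the normal module.

\begin{lemma}\label{lowdepth}
Let $R$ be a Noetherian local ring and $C$ a finite $R$-module with
$C^*=\Hom_R(C,R)$ free. If $\depth R\le1$ then $C\to C^{**}$ is
surjective. If $\depth R=0$ then $C$ is free.
\end{lemma}

\begin{proof}
A finite free presentation $E_1\to E_0\to C\to0$ gives an exact sequence
\[
  0\longrightarrow C^*\longrightarrow E_0^*\longrightarrow E_1^*
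  \longrightarrow T\longrightarrow0 .
\]
So $T$ has finite projective dimension, and $\pd T\le\depth R$ by the
Auslander--Buchsbaum formula. If $\depth R\le1$, the image of
$E_0^*\to E_1^*$ is free and $C^*\to E_0^*$ splits. Thus $E_0\to C^{**}$
is surjective, and this map factors through $C$. If $\depth R=0$ then $T$
is free. In this case $E_0^*\to E_1^*$ is a split surjection followed by
a split injection. The same then holds for its transpose, whose cokernel
is $C$.
\end{proof}


\section{Frobenius neighborhoods}

In this section $A$ has prime characteristic $p$, and $q=p^e$ with
$e\ge1$. We write $F_q^*$ for pull-back by the map $a\mapsto a^q$, both
for modules and for sheaves. If $X\subset U$ has ideal sheaf $\cali$, let
$\cali^{[q]}$ be the ideal generated by the $q$-th powers of the local
sections of $\cali$. It defines the \emph{Frobenius neighborhood} $X_q$
of $X$, and
\[
  \calo_{X_q}\ =\ \calo_U/\cali^{[q]}\ =\ F_q^*\calo_X ,
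\]
where $\calo_X$ is viewed as a sheaf on $U$. The two descriptions lead to
opposite estimates for the cohomology of $X_q$.

\subsection{Counting from above}

\begin{lemma}\label{above}
Let $X\subset U$ be a local complete intersection of codimension $c$ with
unipotent conormal bundle. Then the $\cali$-adic filtration of
$\calo_{X_q}$ can be refined to a filtration with $q^c$ quotients, each
isomorphic to $\calo_X$. In particular, for all $i$
\[
  \ell\big(H^i(U,\calo_{X_q})\big)\ \le\
  q^c\cdot\ell\big(H^i(X,\calo_X)\big).
\]
\end{lemma}

\begin{proof}
Fix a filtration $0=\calc_0\subset\ldots\subset\calc_c=\calc$ and
isomorphisms $\calc_i/\calc_{i-1}\simeq\calo_X$. Call a local basis
$y_1,\ldots,y_c$ of $\calc$ \emph{adapted} if $y_i$ lies in $\calc_i$ and
maps to $1$ in $\calc_i/\calc_{i-1}$. Near a point of $X$ lift such a
basis to generators $f_1,\ldots,f_c$ of $\cali$. They form a regular
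sequence, so
\[
  \textstyle\bigoplus_j\cali^j/\cali^{j+1}\ =\ \calo_X[y_1,\ldots,y_c].
\]
The ideal $\cali^{[q]}$ is generated by the $f_i^q$. Their initial forms
$y_i^q$ are a regular sequence in the graded ring, and hence generate the
ideal of all initial forms of $\cali^{[q]}$ \cite{VV}. The associated
graded algebra of $\calo_{X_q}$ is therefore locally
\[
  \calo_X[y_1,\ldots,y_c]/(y_1^q,\ldots,y_c^q).
\]
It is free on the $q^c$ monomials $y^\alpha$ with $0\le\alpha_i<q$.

Order the monomials of a given degree by putting $\beta<\alpha$ if
$\beta_i<\alpha_i$ for the largest $i$ with $\beta_i\ne\alpha_i$. A change
of adapted basis has the form $y_i\mapsto y_i+\sum_{l<i}u_{il}y_l$. It
changes $y^\alpha$ by a linear combination of monomials $y^\beta$ with
$\beta<\alpha$. So in each degree the span of the $y^\beta$ with
$\beta\le\alpha$ is a globally defined subbundle, and $y^\alpha$ is a
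global basis of its quotient by the preceding one. This is the required
refinement. The inequality follows from the long exact cohomology
sequences.
\end{proof}

\subsection{Counting from below}

\begin{lemma}\label{below}
Assume $A$ complete. Let $M\ne0$ be a finite $A$-module of finite
projective dimension and of depth $s$. Then $\depth F_q^*M=s$ for all $q$,
and there is a constant $\gamma>0$ such that
\[
  \ell\big(H^s_\m(F_q^*M)\big)\ \ge\ \gamma\,q^d
  \qquad\text{for } q\gg0 .
\]
\end{lemma}

\begin{proof}
Let $0\to A^{b_t}\to\cdots\to A^{b_0}$ be the minimal free resolution of
$M$, so $t=d-s$ and $b_t>0$. By the theorem of Peskine and Szpiro,
Frobenius pull-back takes finite free resolutions to finite free
resolutions \cite[Thm.~I.1.7]{PS}, \cite[Thm.~8.2.7]{BH}. So raising all
matrix entries to the $q$-th power gives the minimal free resolution of
$F_q^*M$. This proves the claim on the depth.

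Let $\omega$ be the canonical module of $A$. By local duality
$H^s_\m(F_q^*M)$ is the Matlis dual of $\Ext^t_A(F_q^*M,\omega)$. The
latter is the cokernel of a map $\omega^{b_{t-1}}\to\omega^{b_t}$ given
by a matrix with entries in $\m^q$, where $b_{-1}=0$. Hence it maps onto
$\omega/\m^q\omega$. Since $\dim\omega=d$, the length of this module is a
polynomial of degree $d$ in $q$ for large $q$.
\end{proof}

\subsection{Comparison}

\begin{prop}\label{charp}
Let $A$ have characteristic $p$, and let $X\subset U$ be a local complete
intersection of codimension $c\le d-3$ with unipotent conormal bundle.
Let $M$ be a finite $A$-module of finite projective dimension with
$\depth M\ge2$ and $\widetilde M\simeq\calo_X$. Then:
\begin{enumerate}
\item $\pd M=c$, that is, $\depth M=d-c$.
\item If $M=A/I$ is cyclic, $I$ is generated by a regular sequence of
length $c$.
\end{enumerate}
\end{prop}

\begin{proof}
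The hypotheses pass to the completion and the conclusions descend from
it. So let $A$ be complete.

(1) Put $s=\depth M$. Then $2\le s\le\dim M=d-c$. Suppose $s<d-c$. By
Lemma~\ref{finite} the module $H^{s-1}(X,\calo_X)$ has finite length
$\lambda$. The sheaf on $U$ associated to $F_q^*M$ is $\calo_{X_q}$. As
$s\ge2$ we obtain from (\ref{loccoh}) and Lemmas~\ref{above}
and~\ref{below}
\[
  \gamma\,q^d\ \le\ \ell\big(H^s_\m(F_q^*M)\big)
  \ =\ \ell\big(H^{s-1}(U,\calo_{X_q})\big)\ \le\ \lambda\,q^c
\]
for all large $q$. This is absurd because $c<d$.

(2) Write $R=A/I$. Comparing annihilators shows $\widetilde I=\cali$. By
(1) we have $\depth R=d-c\ge3$, so
\[
  \Gamma(X,\calo_X)=R,\qquad H^1(X,\calo_X)=0 .
\]
Hence $\calc$ is trivial and $\Gamma(X,\calc)\simeq R^c$. We claim that
$I\to\Gamma(X,\calc)$ is surjective.

By Lemma~\ref{above} the kernel $\cali^2/\cali^{[p]}$ of
$\calo_{X_p}\to\calo_U/\cali^2$ is an iterated extension of copies of
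$\calo_X$. Its first cohomology therefore vanishes, and
\[
  \Gamma(U,\calo_{X_p})\longrightarrow\Gamma(U,\calo_U/\cali^2)
\]
is surjective. The left-hand side equals $F_p^*R=A/I^{[p]}$, since this
module has depth at least two by Lemma~\ref{below}. So any
$y\in\Gamma(X,\calc)\subset\Gamma(U,\calo_U/\cali^2)$ is the image of
some $f\in A$. The image of $f$ in $\Gamma(X,\calo_X)=R$ is zero, that
is, $f\in I$. This proves the claim. As $\grade I=c$,
Lemma~\ref{summand} finishes the proof.
\end{proof}


\section{Passage to characteristic zero}

We use the following principle. It is a case of Hochster's finiteness
theorem \cite[Thm.~8.4.1]{BH}, and the method goes back to \cite{PS}.

\begin{lemma}\label{transfer}
Let $x=(x_1,\ldots,x_d)$ and consider finitely many polynomial equations
with coefficients in $\ZZ[x]$. If they have a common solution in
$k[\![x]\!]$ for some field $k$ of characteristic zero, then they have one
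in $k'[\![x]\!]$ for some finite field $k'$.
\end{lemma}

\begin{proof}
By Artin approximation \cite[Thm.~1.10]{Ar} there is a solution in the
henselization of $k[x]$ at the origin. So there is one in an \'etale
$k[x]$-algebra having a $k$-rational point over the origin. This \'etale
algebra, the point and the solution are defined over a finitely generated
subring of $k$. Reduce modulo a maximal ideal of this subring and complete
at the point.
\end{proof}

\begin{prop}\label{anychar}
Proposition~\ref{charp} holds for every Cohen--Macaulay local ring $A$
containing a field.
\end{prop}

\begin{proof}
We may assume that $A$ is complete, with a coefficient field $k$ of
characteristic zero. Let
\[
  E_\bullet:\quad 0\longrightarrow A^{b_t}\longrightarrow\cdots
  \longrightarrow A^{b_0}
\]
be the minimal free resolution of $M$. Then $t\le d-2$. It suffices to
show
\begin{equation}\label{betti}
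  t=c,\qquad\text{and}\qquad b_1=c\ \text{ if }\ b_0=1 ,
\end{equation}
for $c$ generators of an ideal of height $c$ in $A$ form a regular
sequence. We will produce $A'$, $X'$, $M'$ in positive characteristic
that satisfy the hypotheses, with the same numbers $d$, $c$ and $b_i$.

\smallskip\noindent\emph{The ring.}
Let $x_1,\ldots,x_d$ be a system of parameters. Then $A$ is a free module
over $k[\![x]\!]$, with a basis $e_1=1,e_2,\ldots,e_r$ such that
$\m=(x,e_2,\ldots,e_r)$. The structure constants satisfy polynomial
equations saying that the product is commutative and associative with
unit $e_1$. With further unknowns for the coefficients we can also
express that fixed powers of $e_2,\ldots,e_r$ lie in $(x)$. Any solution
of these equations in $k'[\![x]\!]$ defines an algebra $A'$ that is free
of rank $r$ over $k'[\![x]\!]$ and local, with maximal ideal
$\m'=(x,e_2,\ldots,e_r)$. So $A'$ is Cohen--Macaulay of dimension $d$, and
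$x$ is a system of parameters.

An element of $A$ is an $r$-tuple of power series. Thus by
Lemma~\ref{transfer} any finite list of elements of $A$, with finitely
many polynomial identities over $\ZZ$ among them, the $x_i$ and the $e_j$,
can be reproduced in a suitable $A'$. Membership in an ideal with given
generators is such an identity once the coefficients are added to the
list. The same goes for identities in a localization $A_g$, after
multiplication by a fixed power of $g$.

\smallskip\noindent\emph{The identities.}
Cover $U$ by finitely many sets $U_\alpha=\Spec A_{g_\alpha}$,
$g_\alpha\in\m$, on which $\cali$ has generators
$f_\alpha=(f_{\alpha1},\ldots,f_{\alpha c})$ of the following kind. If
$U_\alpha$ meets $X$ they induce an adapted basis of $\calc$, as in the
proof of Lemma~\ref{above}. Otherwise $f_\alpha=(1,\ldots,1)$. In both
cases the Koszul complex $K_\bullet(f_\alpha)$ is a free resolution of
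$A_{g_\alpha}/(f_\alpha)$. So the isomorphism $\widetilde M\simeq\calo_X$
lifts to homotopy equivalences
\[
  \psi_\alpha:E_\bullet\otimes A_{g_\alpha}\longrightarrow
  K_\bullet(f_\alpha).
\]
Choose homotopy inverses and homotopies. Finally let
$z_1,\ldots,z_{d-c}\in\m$ be a system of parameters for $M$. We record
the following facts, each of which amounts to finitely many identities.
\begin{itemize}
\item[(a)] $E_\bullet$ is a complex. Its matrix entries, the $g_\alpha$
and the $z_j$ lie in $\m$. A fixed power of each $x_i$ lies in the ideal
generated by the $g_\alpha$.
\item[(b)] $\psi_\alpha$ and its chosen inverse are maps of complexes,
and they are inverse to each other up to the chosen homotopies.
\item[(c)] In $A_{g_\alpha g_\beta}$ the components of degree zero of
$\psi_\alpha$ and $\psi_\beta$ agree modulo $(f_\beta)$.
\item[(d)] In $A_{g_\alpha g_\beta}$ we have
$f_{\alpha i}-f_{\beta i}\in(f_{\beta1},\ldots,f_{\beta,i-1})+(f_\beta)^2$.
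\item[(e)] In $A_{g_\alpha}$ we have $1\in(f_\alpha,z_1,\ldots,z_{d-c})$.
\end{itemize}

\smallskip\noindent\emph{The new data.}
Reproduce all this in a ring $A'$ of positive characteristic, and mark
the new objects by primes. Put $M'=H_0(E'_\bullet)$. By (a) we have
$M'\ne0$, and the $U'_\alpha$ cover the punctured spectrum $U'$. By (b)
the module $M'_{g'_\alpha}$ is isomorphic to
$A'_{g'_\alpha}/(f'_\alpha)$. So the ideals $(f'_\alpha)$ are the
localizations of the annihilator of $M'$, and they define a closed
subscheme $X'\subset U'$. By (c) the local isomorphisms glue to
$\widetilde{M'}\simeq\calo_{X'}$.

By (e) the module $M'/(z')M'$ has finite length, so $\dim M'\le d-c$.
Hence all points of $X'$ are primes of height at least $c$. Since $A'$ is
Cohen--Macaulay, $f'_\alpha$ is a regular sequence at each point of
$X'\cap U'_\alpha$. It now follows from (b) that $H_i(E'_\bullet)$ has
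finite length for $i>0$. The acyclicity lemma \cite[Lemme~I.1.8]{PS} says
that a complex of finite free modules with this property and of length at
most $\depth A'$ is exact in positive degrees. Thus $E'_\bullet$ is the
minimal free resolution of $M'$, and $\depth M'=d-t\ge2$. In particular
$X'$ is not empty. So $X'$ is a local complete intersection of
codimension $c$, and by (d) its conormal bundle is unipotent.

Proposition~\ref{charp} applied to $M'$ now gives (\ref{betti}).
\end{proof}


\section{Criteria for complete intersections}

\subsection{Free normal modules}
Let $I\subset A$ be a proper ideal of finite projective dimension and
$R=A/I$. Denote by $Z(I)$ the set of primes $\pp\supset I$ for which
$I_\pp$ is not generated by a regular sequence. By the theorem of Ferrand
and Vasconcelos this is the locus where $I/I^2$ is not free, so it is
closed. Our first criterion takes the form of a purity statement.

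\begin{theorem}\label{thm_module}
Let $A$ be a Cohen--Macaulay local ring containing a field, and let
$I\subset A$ be a proper ideal of finite projective dimension such that
$N_I$ is free over $R=A/I$. Then every generic point $\pp$ of $Z(I)$
satisfies
\[
  \depth R_\pp\ =\ \dim R_\pp\ =\ 2 .
\]
In particular, if $I_\pp$ is generated by a regular sequence whenever
$\dim R_\pp\le2$, then $I$ is generated by a regular sequence.
\end{theorem}

\begin{proof}
We may assume $I\ne0$, so $\grade I\ge1$. Let $c$ be the rank of $N_I$.
If $\qq$ is a minimal prime of $I$ then $(I/I^2)_\qq$ is free of rank $c$
by Lemma~\ref{lowdepth}. By Ferrand and Vasconcelos $I_\qq$ is generated
by a regular sequence of length $c$. Thus all minimal primes of $I$ have
height $c$.

Localizing at $\pp$ we may assume $Z(I)=\{\m\}$. We then have
$\grade I=c$ and $\dim R=d-c$. If $\depth R\le1$, Lemma~\ref{lowdepth}
provides a surjection $I/I^2\to N_I^*\simeq R^c$, and Lemma~\ref{summand}
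contradicts $\m\in Z(I)$. So $\depth R\ge2$.

Suppose $\dim R\ge3$. Then $X=\Spec R\cap U$ is a local complete
intersection of codimension $c\le d-3$, and its normal bundle
$\widetilde{N_I}$ is trivial. Proposition~\ref{anychar} with $M=R$ again
contradicts $\m\in Z(I)$. Hence $\dim R=\depth R=2$.
\end{proof}

For a reduced algebra over a perfect field, being a complete intersection
is equivalent to $\pd\Omega\le1$ \cite{Fe}. The theorem allows one to
disregard the torsion of $\Omega$ when the singular locus is small.

\begin{cor}
Let $R$ be a normal local domain, essentially of finite type over a
perfect field $k$ and regular in codimension two. If
$\Omega_{R/k}/\text{\rm torsion}$ has projective dimension at most one,
then $R$ is a complete intersection.
\end{cor}

\begin{proof}
Write $R=A/I$ with $A$ a localization of a polynomial ring over $k$. The
kernel $K$ of $\Omega_{A/k}\otimes R\to\Omega_{R/k}/\text{torsion}$ is
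free. The natural map $I/I^2\to K$ is an isomorphism on the smooth locus.
Its dual $K^*\to N_I$ is then a map of reflexive modules that is bijective
in codimension one, and hence bijective. So Theorem~\ref{thm_module}
applies.
\end{proof}

\begin{rem}
Let $A$ be regular and consider the case that Theorem~\ref{thm_module}
leaves undecided: $N_I$ is free, $Z(I)=\{\m\}$, and $R$ is
Cohen--Macaulay of dimension two. The canonical module of $R$ has depth
two and restricts to the determinant of the normal bundle on $U$. So $R$
is Gorenstein. Gorenstein ideals of height at most two are complete
intersections. In height three $I/I^2$ is Cohen--Macaulay \cite{He},
hence equal to the free module $\Gamma(U,\calc)$. Both cases contradict
$\m\in Z(I)$. In a regular local ring containing a field, an ideal of
height at most three with free normal module is therefore always a
complete intersection.
\end{rem}

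\subsection{Trivial normal bundles}
If only the normal \emph{bundle} of $X\subset U$ is known to be trivial,
one must also show that $A\to\Gamma(X,\calo_X)$ is surjective. For this
we use the following vanishing theorem, due to Peskine and Szpiro
\cite{PS} in positive characteristic and to Ogus \cite{Og} in
characteristic zero; see also \cite[Thm.~2.9]{HL}.

\begin{quote}
Let $A=k[\![x_1,\ldots,x_d]\!]$ with $k$ separably closed, and let $I$ be
an ideal such that $\dim A/I\ge2$ and $\Spec(A/I)\cap U$ is connected.
Then $H^{d-1}_I(A)=0$.
\end{quote}

\begin{theorem}\label{thm_bundle}
Let $A=k[\![x_1,\ldots,x_d]\!]$ with $k$ separably closed, and let
$X\subset U$ be a connected local complete intersection of codimension
$c\le d-3$ with unipotent normal bundle. Then the ideal $I$ of $X$ is
generated by a regular sequence of length $c$.
\end{theorem}

\begin{proof}
The module $M=\Gamma(X,\calo_X)$ is finite by Lemma~\ref{finite}. It
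satisfies $\widetilde M=\calo_X$, has depth at least two by
(\ref{loccoh}), and has finite projective dimension since $A$ is regular.
Proposition~\ref{anychar} gives $\depth M=d-c\ge3$, so $H^1(X,\calo_X)=0$.
Consequently $\calc$ and all $\cali^j/\cali^{j+1}=S^j\calc$ are trivial
bundles without first cohomology, and the maps
\[
  \Gamma(U,\calo_U/\cali^{j+1})\longrightarrow\Gamma(U,\calo_U/\cali^j)
\]
are surjective. Dividing by the images of $A$ we see that
$H^1_\m(A/I^{j+1})\to H^1_\m(A/I^j)$ is surjective for all $j\ge1$. By
local duality the maps
\[
  \Ext^{d-1}_A(A/I^j,A)\longrightarrow\Ext^{d-1}_A(A/I^{j+1},A)
\]
are injective. Their direct limit is $H^{d-1}_I(A)=0$. So all these
modules vanish, and in particular $H^1_\m(A/I)=0$. This means $M=A/I$,
and the second part of Proposition~\ref{anychar} applies.
\end{proof}

\begin{expl}\label{sharp}
1)\ \ The bound $c\le d-3$ is sharp. Let $B=k[\![u,v]\!]$ and
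$R=k[\![u,uv,v^2,v^3]\!]$, a quotient of $A=k[\![x_1,\ldots,x_4]\!]$. The
vector space $B/R$ is spanned by $v$. So the punctured spectrum $X$ of
$R$ is isomorphic to that of $B$, and it is a connected regular subscheme
of $U$ of codimension $2=d-2$. Every vector bundle on $X$ is trivial,
because reflexive $B$-modules are free. But $\depth R=1$, so $R$ is not a
complete intersection. This is no counterexample to Vasconcelos'
conjecture: by Theorem~\ref{thm_module} the normal module is not free
over $R$.

\smallskip\noindent
2)\ \ Connectedness cannot be omitted, as two three-dimensional linear
spaces in six-space meeting only at the origin show.
\end{expl}

\begin{cor}
Let $(Y,0)\subset(\CC^d,0)$ be a reduced and irreducible analytic germ of
dimension at least three with an isolated singularity. If the normal
bundle of $Y\setminus\{0\}$ is holomorphically trivial near $0$, then
$(Y,0)$ is a complete intersection.
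\end{cor}

\begin{proof}
Let $\nu:Y'\to Y$ be the normalization and
$\caln={\mathcal H}om(\cali_Y/\cali_Y^2,\nu_*\calo_{Y'})$. This coherent
sheaf restricts to the normal bundle on $Y\setminus\{0\}$, and by
Riemann's extension theorem on $Y'$ its sections extend over $0$. A frame
of the normal bundle thus gives a map $\calo_Y^c\to\caln$ with kernel and
cokernel supported at $0$. So the normal bundle is also trivial on the
punctured spectrum of the completion of $\calo_{Y,0}$. This completion is
a domain, and Theorem~\ref{thm_bundle} applies to it.
\end{proof}

\subsection{Projective schemes}
It remains to specialize to cones.

\begin{cor}\label{cor_proj}
Let $k$ be an algebraically closed field of any characteristic, and let
$Y\subset\PP^n_k$ be a connected closed subscheme that is a local
complete intersection of codimension $c\ge1$ and dimension at least two.
Assume that the normal bundle of $Y$ has a filtration by subbundles with
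quotients $\calo_Y(a_1),\ldots,\calo_Y(a_c)$. Then $Y$ is a complete
intersection of hypersurfaces of degrees $a_1,\ldots,a_c$.
\end{cor}

\begin{proof}
Let $J\subset S=k[x_0,\ldots,x_n]$ be the saturated homogeneous ideal of
$Y$, and put $A=k[\![x_0,\ldots,x_n]\!]$, $d=n+1$. The projection
$U\to\PP^n$ is flat and trivializes $\calo(1)$. So the preimage
$X\subset U$ of $Y$ is a local complete intersection of codimension
$c\le d-3$ with unipotent normal bundle. Its ideal is $JA$, since $A/JA$
has positive depth. Homogeneous primes of $S$ remain prime in $A$. Hence
the irreducible components of $X$ correspond to those of $Y$, and two of
them meet exactly when the corresponding components of $Y$ do. Thus $X$
is connected. By Theorem~\ref{thm_bundle} the ideal $JA$ has $c$
generators, and so $J$ is generated by $c$ forms, say of degrees
$d_1,\ldots,d_c$.

Now $H^1(Y,\calo_Y(j))=0$ for all $j$, so the filtration splits and
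$\bigoplus\calo_Y(a_i)\simeq\bigoplus\calo_Y(d_i)$. Taking sections of
all twists gives an isomorphism of graded free $S/J$-modules. Therefore
the $a_i$ agree with the $d_i$ up to order.
\end{proof}


\end{document}
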